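\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{quest}[thm]{Question}
\numberwithin{equation}{section}

\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\subset}{\subseteq}
\renewcommand{\supset}{\supseteq}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Cat}{\mathscr C}
\newcommand{\Alg}{\mathscr A}
\newcommand{\Blg}{\mathscr B}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
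\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ptr}{ptr}
\DeclareMathOperator{\fix}{fix}

\begin{document}
\title{A Jordan theorem for quantum permutation groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove quantum versions of the theorems of Jordan and Bochert. There is an absolute constant $c>0$ such that a doubly transitive quantum group $G\subset S_N^+$ containing a non-trivial permutation that moves at most $cN$ points is either $S_N^+$ or a cocycle twist of $A_N$ or $S_N$. The same holds for primitive $G$ with $c\sqrt N$ in place of $cN$. Non-classical twists do occur. We also give a spectral version, which assumes no classical element and in which one more family appears. The main step is to construct a symmetric braiding on the representation category of $G$ from one element close to the identity.
\end{abstract}

\maketitle

\section*{Introduction}

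The groups $O_N$, $H_N$ and $S_N$ have free quantum versions, whereas none is known for their subgroups of index two defined by a sign. Gromada \cite{Gro20} raised this problem for $SO_N$, for the Coxeter groups $D_N$ and for the alternating groups $A_N$. He constructed a candidate $D_4^+$, which later turned out to be isomorphic to a cocycle twist of the classical group $SO_4$ \cite{Gro22}. For $A_N$, the natural place to look is Wang's quantum permutation group $S_N^+$ \cite{Wan98}, and the underlying problem is to describe the large quantum subgroups of $S_N^+$.

Very little has been published on this, even for subgroups containing all of $S_N$. Banica and Bichon \cite{BB09} conjectured that $S_N$ is maximal in $S_N^+$. This was proved for $N\le5$ \cite{BB09,Ban21}. For general $N$, Freslon--Speicher and McCarthy showed that a counterexample cannot be told from $S_N^+$ by moments of order at most six; see \cite{McC26}, which surveys the problem.

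In classical group theory, a single element is enough to recognize $A_N$ and $S_N$. By Jordan's theorem \cite{Jor70}, they are the only primitive groups containing a 3-cycle. By Bochert's theorem \cite{Boc92}, they are the only doubly transitive groups containing a non-trivial permutation that moves fewer than $N/4-1$ points. Our main result is the quantum version of these two theorems.

\begin{mainthm}\label{T.A}
There is a constant $c>0$ with the following property. Let $G\subset S_N^+$ contain a permutation $g\ne1$, and suppose that either
\begin{enumerate}
\item $G$ is doubly transitive and $g$ moves at most $cN$ points, or
\item $G$ is primitive and $g$ moves at most $c\sqrt N$ points.
\end{enumerate}
Then $G=S_N^+$, or $G$ is a cocycle twist of $A_N$ or of $S_N$.
\end{mainthm}

The orders $N$ and $\sqrt N$ are optimal already for classical groups. The twists cannot be left out: there are non-classical twists of $A_N$ and $S_N$ that act on $N$ points and contain 3-cycles (Example~\ref{E.twist}). So, for large $N$, quantum analogues of $A_N$ in Jordan's sense exist, but they all have the representation category of a classical group. As a special case, no liberation of $A_N$ exists inside $S_N^+$ (Corollary~\ref{C.alt}).

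A quantum group may have few classical elements. The intrinsic substitute for the number of fixed points is the spectrum of the character $\chi=\sum_xu_{xx}$ in the universal C*-algebra $C^{\rm u}(G)$. In these terms we obtain the following.

\begin{mainthm}\label{T.B}
There is a constant $c>0$ with the following property. Let $N\ge1/c$ and let $G\subsetneq S_N^+$ be 4-transitive. Suppose that the spectrum of $\chi$ meets the open interval $((1-c)N,N)$. Then, for $K=A_N$ or $K=S_N$, one of the following holds:
\begin{enumerate}
\item $G$ is a cocycle twist of $K$;
\item the category of $G$-equivariant $\C^N$-bimodules is equivalent to $\Rep K$.
\end{enumerate}
In particular, $G$ is finite of order $N!/2$ or $N!$.
\end{mainthm}

The second alternative also occurs (Example~\ref{E.dual}). We have not computed $c$, and so the theorems say nothing about small $N$.

The proofs study the first intertwiner of $G$ that is not a combination of non-crossing partitions. In Section~\ref{sec.gap} we show that it has exactly four legs. In Section~\ref{sec.approx} we show that it behaves approximately like the crossing partition. In Section~\ref{sec.exact}, the core of the article, we turn the approximate relations into exact ones. Section~\ref{sec.main} identifies the resulting categories. We work with Jones's annular modules and quadratic tangles \cite{Jon01,Jon12}. The estimate of Section~\ref{sec.gap} adapts two known ideas: \.Zuk's passage from links to a spectral gap \cite{Zuk03}, and the use of large multiplicities by Sarnak and Xue \cite{SX91}. The classification of finite simple groups is not used.

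\section{Preliminaries}

\subsection{Quantum permutation groups}
The algebra $O(S_N^+)$ is generated by the entries of an $N\times N$ matrix $u$ of projections whose rows and columns sum to one. Let $G\subset S_N^+$ be a quantum subgroup. A permutation $g$ \emph{lies in} $G$ if $u_{xy}\mapsto\delta_{x,gy}$ defines a character of $O(G)$.

\begin{defn}
We call $G$ \emph{$t$-transitive} if $\dim\Mor(1,u^{\otimes n})$ is at most the number of partitions of $n$ points for all $n\le t$. For $n=1,2,3,4$ these numbers are $1,2,5,15$.
\end{defn}

For classical groups this is the usual notion. The algebra $\Mor(u,u)$ is spanned by the relations of a coherent configuration, called the \emph{orbitals} of $G$ \cite{LMR20}. We call $G$ \emph{primitive} if it is transitive and every non-diagonal orbital is a connected graph. The \emph{cocycle twists} of a finite group $K$ are the quantum groups whose representation category is unitarily monoidally equivalent to $\Rep K$.

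\subsection{The planar algebra}
Let $G$ be transitive, $N\ge5$, and write $\delta=\sqrt N=q+q^{-1}$ with $q>1$. Put $[n]=(q^n-q^{-n})/(q-q^{-1})$. Since $\C^N$ is a Frobenius algebra in $\Rep G$, we have $u=X\otimes\bar X$ in the C*-2-category of equivariant modules and bimodules, where $X$ has dimension $\delta$. The intertwiners form a subfactor planar algebra $P$ \cite{Ban05}. In pictures, every tensor factor $u$ is fattened into two \emph{strands}, and non-crossing partitions become Temperley--Lieb diagrams.

The regions of a diagram have two colours. One corresponds to $\Rep G$ and the other to the category of equivariant $\C^N$-bimodules. We call the colours $+$ and $-$, and the two categories $\Cat_+$ and $\Cat_-$. Which is which will be decided in Section~\ref{sec.approx}. Objects of both categories have integer dimensions. Indeed, for an equivariant bimodule $Y$ the function $x\mapsto\dim e_xY$ is invariant, hence constant, and its value is $d(Y)$.

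Let $X^n$ be an alternating product of $n$ factors $X,\bar X$, and let $P_n=\Mor(1,X^{2n})$. Let $f_n$ be the Jones--Wenzl projection, $V_n$ its range and $d_n=[n+1]$ its dimension. A superscript $\pm$ gives the colour of the region on the left. We write $\Tr$ for the categorical trace and $\|z\|_2^2=\Tr z^*z$. This norm is invariant under rotation, and a partial trace over one strand satisfies $\|\ptr z\|_2^2\le\delta\|z\|_2^2$. A morphism is \emph{uncappable} if joining any two neighbouring strands gives zero.

A \emph{window} of $\zeta\in P_n$ is a cyclic interval of strands, and its colour is that of the region before it. The \emph{marginal} of $\zeta$ on a window is the partial trace of $\zeta\zeta^*$ over the other strands. If $p$ is a projection acting on a window, we call $\|p\zeta\|^2/\|\zeta\|^2$ the \emph{probability} that the window lies in the range of $p$.

By Tannaka--Krein duality, $G=S_N^+$ if and only if $P$ is spanned by Temperley--Lieb diagrams. Otherwise, let $k$ be the least $n$ for which $P_n$ is larger. Let $W\subset P_k$ be the orthogonal complement of the Temperley--Lieb diagrams, which is the space of uncappable vectors, and let $w=\dim W\ge1$. The following facts are immediate from the minimality of $k$.
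\begin{itemize}
\item The objects $V_n$ with $n<k$ are irreducible, and $\End(V_k)=\C f_k\oplus W$.
\item The marginal of a unit vector $\xi\in W$ on $n<k$ strands is $f_n/d_n$.
\item We have $W=\Mor(V_{k-1},V_{k+1})$, and $\xi^*\xi'=\langle\xi',\xi\rangle f_{k-1}/d_{k-1}$ there.
\item An irreducible $Y\subset V_k$ has $V_{k-1}\subset Y\otimes X$, so $d(Y)\ge d_{k-1}/\delta$.
\end{itemize}

\subsection{Diagrams with a hole}\label{secc.hole}
Let $\pi$ be a $*$-representation of $O(G)$ on a Hilbert space $H$. Let $v\in H$ be a unit vector with $\pi(\chi)v=\mu^2v$, where $0<\mu<\delta$, and put $\lambda=\mu/\delta$. Every point $\mu^2\in(0,N)$ of the spectrum of $\chi$ arises in this way.

These data define a Hilbert module over the annular tangles of $P$; see \cite{Jon01,GJ16}. A diagram with a hole is evaluated by placing $v$ in the hole and drawing a line from the hole to the boundary, where $\pi(u)$ acts on each copy of $u$ that the line crosses. The line can be pulled across all elements of $P$, as these are intertwiners. For a hole of the other colour, we surround $v$ by one strand and divide by $\mu$. Thus, for either colour, a closed strand around the hole can be removed at the cost of a factor $\mu$.

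For $\zeta\in P_n$, number the strands by $\Z_{2n}$, let region $i$ follow strand $i$, and let $\zeta^i$ be the diagram $\zeta$ with the hole in region $i$. Concretely, for $\zeta\in\Mor(1,u^{\otimes n})$ these are the vectors
\[
\zeta^{2i}=u_{[1]}\cdots u_{[i]}(v\otimes\zeta),\qquad
\zeta^{2i+1}=\lambda^{-1}u_{[1]}\cdots u_{[i]}\Delta_{[i+1]}(v\otimes\zeta)
\]
in $H\otimes(\C^N)^{\otimes n}$. Here $\Delta=\sum_x\pi(u_{xx})\otimes e_{xx}$, and $[i]$ indicates the tensor factor. We use three properties of the module.

\smallskip\noindent(M1) Morphisms of $P$ act compatibly with adjoints, hence with norm at most their operator norm. If $z$ acts on a window and region $i$ is not interior to that window, then $(z\zeta)^i=z\zeta^i$.

\smallskip\noindent(M2) Closing $z\in\End(X^n)$ around the hole and pairing with the empty diagram defines a trace $\phi(z)$. For irreducible $Y$, put $\lambda(Y)=\phi(1_Y)/d(Y)$. For a window $I$, let $\lambda_I$ act on $I$ as $\lambda(Y)$ on each $Y$-isotypic part. Then
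\[
\langle\zeta^j,\eta^i\rangle=\langle\lambda_{[i+1,j]}\zeta,\eta\rangle .
\]
If $T_n$ is the polynomial with $T_n(\delta)=[n+1]$ for all $\delta$, then $\phi(f_n)=T_n(\mu)$. We write $\lambda_n=T_n(\mu)/T_n(\delta)$.

\smallskip\noindent(M3) Let $T$ be a linear combination of maps $\zeta\mapsto z(z'\zeta)^i$, where $z,z'$ act on a fixed window $I$ and the regions $i$ are interior or adjacent to $I$. Then there is a positive morphism $t$ on $I$ with $\|T\zeta\|^2=\langle t\zeta,\zeta\rangle$ for all $\zeta$ of all lengths. Indeed, the closed diagram computing $\|T\zeta\|^2$ is a linear function of the marginal of $\zeta$ on $I$.

\subsection{The asymptotic setting}\label{secc.setting}
In Sections \ref{sec.gap}--\ref{sec.exact} we consider a sequence of data $(G,\pi,v)$ with $G\ne S_N^+$, $N\to\infty$ and $\lambda\to1$. We assume one of the following.
\begin{itemize}
\item[(A)] $G$ is doubly transitive, and $\pi$ is the character of a permutation $g\ne1$ with support $S$. Then $\mu^2=N-|S|$, so $|S|=o(N)$ and $1-\lambda\ge|S|/2N$.
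\item[(B)] $G$ is 4-transitive. Then $k\ge4$, and $w=1$ if $k=4$.
\end{itemize}
All statements are meant for sufficiently late terms, and we pass to subsequences freely. Note that $\delta=(1+o(1))q$, and that $d_n=(1+o(1))q^n$ uniformly in $n$.

\section{The first crossing has four legs}\label{sec.gap}

\subsection{A trace estimate}
Let $v_j$ be the diagram of $j$ nested cups with the hole inside, and put $\omega_j=f_{2j}v_j$. For $z\in\End(V_{a+b})$, let $\hat z\in\Mor(X^{2a},X^{2b})$ be the rotation of $z$ whose input consists of the $a$ leftmost strands at the top and at the bottom. Closing the left strands around one hole and the right strands around the other, we get
\[
\phi(z)=\langle\hat zv_a,v_b\rangle .
\]
If $z$ is uncappable, this equals $\langle\hat z\omega_a,\omega_b\rangle$.

\begin{lem}\label{L.trace}
Let $a,b\ge1$ and $z\in\End(V_{a+b})$.
\begin{enumerate}
\item We have $\|\omega_j\|^2\le2(1-\lambda)d_j$ for $j\ge1$.
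\item If $2a<k$, then $|\langle\hat z\omega_a,\omega_b\rangle|\le2(1-\lambda)\|z\|_2\,(d_ad_b/d_{2a})^{1/2}$.
\item Suppose that the partial traces of $z$ onto all three intervals of $a+b-2$ strands vanish. Let $z_L,z_R$ be the partial traces over the leftmost and the rightmost strand. Then $z_L,z_R$ are uncappable and
\[
\phi(z)=\langle\hat z\omega_a,\omega_b\rangle+\kappa_a\phi(z_L)+\kappa_b\phi(z_R),
\]
where $\kappa_j=\mu[j]^2/[2j]=1+o(1)$ uniformly in $j$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $\psi\in P_j$ be $f_j$ bent into a vector. Then $f_{2j}\psi^j=\omega_j$. Moreover $f_{2j}\psi^{j-1}=0$, because the innermost cup does not enclose the hole. By (M2), $\|\psi^j-\psi^{j-1}\|^2=2(1-\lambda)d_j$.

(2) As $V_{2a}$ is irreducible, $\hat zf_{2a}$ is a multiple of an isometry. Its operator norm is therefore at most $\|z\|_2\,d_{2a}^{-1/2}$. Now use (1).

(3) Expand $f_{2a}$ in $\omega_a=f_{2a}v_a$ into diagrams. The morphism $\hat z$ kills a cup in any position but the middle one, and it kills two nested cups in the middle. A cap placed on $v_a$ off the middle creates a further cup, while the middle cap gives $\mu v_{a-1}$. Hence only the identity and the cup--cap diagram in the middle contribute. The latter has coefficient $-[a]^2/[2a]$ in $f_{2a}$ \cite{Mor17}. So $\hat zv_a=\hat z\omega_a+\kappa_a\hat z_Lv_{a-1}$. Pair this with $v_b$ and treat $v_b$ in the same way in the first term.
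\end{proof}

We apply the lemma to one specific element. Take an orthonormal basis $\xi_1,\dots,\xi_w$ of $W=\Mor(V_{k-1},V_{k+1})$ and put
\begin{equation}\label{eq.z}
\rho=\frac1w\sum_i\xi_i\xi_i^*,\qquad z=\rho-\frac{f_{k+1}}{d_{k+1}}.
\end{equation}
Both terms of $z$ have partial trace $f_{k-1}/d_{k-1}$ on every interval of $k-1$ strands, so Lemma~\ref{L.trace}(3) applies. Since $wd_{k-1}\rho$ is a projection onto $w$ copies of $V_{k-1}$, we have
\begin{equation}\label{eq.znorm}
\phi(z)=\lambda_{k-1}-\lambda_{k+1},\qquad
\|z\|_2^2\le\frac1{wd_{k-1}},\qquad
\|z_L\|_2^2,\ \|z_R\|_2^2\le\frac\delta{wd_{k-1}}.
\end{equation}

\subsection{Determining $k$}

\begin{prop}\label{P.k}
We have $k=4$.
\end{prop}
\begin{proof}
Suppose $k\ge5$. Put $a=\lfloor(k-1)/2\rfloor\ge2$ and $b=k+1-a$. Apply Lemma~\ref{L.trace}(2) to $z$ with the splitting $(a,b)$, and to $z_L,z_R$ with the splitting $(a,k-a)$. By Lemma~\ref{L.trace}(3) and \eqref{eq.znorm},
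\[
\lambda_{k-1}-\lambda_{k+1}=O\bigl((1-\lambda)q^{1-a}\bigr)
\]
uniformly in $k$. On the other hand, $r_j=T_{j+1}/T_j$ satisfies $r_0(x)=x$ and $r_j(x)=x-1/r_{j-1}(x)$. By induction, for $x\ge2$ we have $x-1\le r_j(x)\le x$, and $r_j(x)/x$ is non-decreasing. Hence $1/2\le\lambda_{j+1}/\lambda_j\le\lambda$, and $\lambda_{k-1}-\lambda_{k+1}\ge2^{-k}(1-\lambda)$. Since $k\le6(a-1)$ and $q\to\infty$, this is a contradiction.

It remains to exclude $k=3$ in case (A). A unit vector $\xi\in W$ is then a function of three indices. Its marginals on two strands, of the two colours, say that
\[
\sum_{y,y'}\xi(x,y,y')\overline{\xi(x',y,y')}=\frac{\delta_{xx'}-1/N}{N-1},\qquad
\sum_{y'}|\xi(x,y,y')|^2=\frac{1-\delta_{xy}}{N(N-1)},
\]
and likewise after a cyclic rotation of the arguments. As $\xi$ is $g$-invariant, $\xi(gx,y,y')=\xi(x,y,y')$ whenever $y,y'\notin S$. Therefore
\[
\frac{2|S|}{N-1}=\sum_{x\in S}\sum_{y,y'}|\xi(gx,y,y')-\xi(x,y,y')|^2\le\frac{8|S|(|S|-1)}{N(N-1)} .
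\]
So $|S|>N/4$, contrary to $|S|=o(N)$.
\end{proof}

\section{An approximate crossing}\label{sec.approx}

From now on $k=4$.

\subsection{Increments}
For irreducible $Y$ put $C(Y)=(1-\Re\lambda(Y))/(1-\lambda)$, and let $C_I$ be the corresponding operator on a window $I$. Define
\[
D_i\zeta=\frac{\zeta^i-\zeta^{i-1}}{\sqrt{2(1-\lambda)}},\qquad
(i,j)_\zeta=\Re\langle D_i\zeta,D_j\zeta\rangle .
\]
By (M2),
\begin{equation}\label{eq.sum}
\|D_i\zeta\|=\|\zeta\|,\qquad
\Bigl\|\sum_{i\in I}D_i\zeta\Bigr\|^2=\langle C_I\zeta,\zeta\rangle,\qquad
\sum_{i\in\Z_{2n}}D_i\zeta=0 .
\end{equation}
In particular $0\le C_I\le|I|^2$. For fixed $n$, the number $\lambda_n$ is a polynomial in $\lambda$ with value one at $\lambda=1$, and its coefficients differ from those of $\lambda^n$ by $O(\delta^{-2})$. Hence
\begin{equation}\label{eq.Cn}
1-\lambda_n=(n+o(1))(1-\lambda).
\end{equation}
So $C(V_n)=n+o(1)$ for $n\le3$, and the average of $C$ over $V_4$ is $4+o(1)$.

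\begin{lem}\label{L.short}
Let $\zeta,\eta\in P_n$ be unit vectors, and let $e_i$ be the Jones projection on the strands $i,i+1$.
\begin{enumerate}
\item $(i,i+1)_\zeta=-\|e_i\zeta\|^2+o(1)$.
\item $\langle D_i\zeta,D_{i+2}\eta\rangle=o(1)$.
\item If the window $I=[i,i+3]$ of $\zeta$ lies in $V_4$, then $(i,i+3)_\zeta=\frac12\langle C_I\zeta,\zeta\rangle-2+o(1)$.
\end{enumerate}
\end{lem}
\begin{proof}
By (M2), the form $(i,j)_\zeta$ is given by the operator
\[
\tfrac12\bigl(C_{[i,j]}-C_{[i,j-1]}-C_{[i+1,j]}+C_{[i+1,j-1]}\bigr).
\]
On at most three strands all $\lambda(Y)$ are real, so there this operator also gives the sesquilinear form. In operator norm,
\[
C_{[i,i+1]}=2-2e_i+o(1),\qquad C_{[i,i+2]}=3-2(e_i\vee e_{i+1})+o(1).
\]
Since $\|e_i+e_{i+1}-e_i\vee e_{i+1}\|=1/\delta$, all three claims follow.
\end{proof}

\subsection{Choosing the colours}
We shall use the following observation twice. Let $p,p'$ be projections. Let $t_i$ be isometries from pairwise non-isomorphic irreducibles $Y_i$ with $pt_i=t_i+o(1)$ and $p't_i=t_i+o(1)$. Compressing $pp'p$ to their mutually orthogonal ranges gives
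\begin{equation}\label{eq.count}
\Tr(pp')\ge(1-o(1))\sum_id(Y_i).
\end{equation}

If $w=1$, then $V_4^\pm$ has two irreducible summands. Let $U_\pm$ be the smaller one (either one in case of a tie) and $p_\pm$ its projection. A unit vector $\xi\in W$ is proportional to $p_\pm-(d(U_\pm)/d_4)f_4$. So each of its windows of four strands and colour $\pm$ lies in $U_\pm$ with probability $1-d(U_\pm)/d_4$.

\begin{lem}\label{L.both}
If $w=1$ and both $d(U_+)$ and $d(U_-)$ are $o(\delta^4)$, then $d(U_+)d(U_-)\ge(1-o(1))\delta^6$.
\end{lem}
\begin{proof}
Taking partial traces onto the three middle strands, we find
\[
\Tr\bigl((p_+\otimes1)(1\otimes p_-)\bigr)=d(U_+)d(U_-)/d_3 .
\]
Apply \eqref{eq.count} to the isometry $V_3\to V_5$ given by $\xi$.
\end{proof}

\begin{lem}\label{L.spread}
The colours can be named so that, uniformly over all morphisms $T$ with domain $V_4^+$,
\begin{equation}\label{eq.spread}
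\|T\omega_2\|^2=o(1-\lambda)\,\|T\|_2^2 .
\end{equation}
In case (A) we can take $\Cat_+=\Rep G$.
\end{lem}
\begin{proof}
In case (B), Lemma~\ref{L.both} lets us assume $d(U_+)\ge\delta^3/2$. Then $\|T\|^2\le2\delta^{-3}\|T\|_2^2$, and Lemma~\ref{L.trace}(1) gives the claim.

In case (A), let $\Cat_+=\Rep G$. Then $v_2=\sum_xe_{gx}\otimes e_x$. Since $f_4$ kills the vectors $e_x\otimes e_x$, we have $\omega_2=f_4\sum_{x\in S}e_{gx}\otimes e_x$. The diagonal entries of the matrix $T^*T$ are its partial trace onto the two middle strands. This is a multiple of $f_2$, so $\|T(e_x\otimes e_y)\|^2=\|T\|_2^2/N(N-1)$ for $x\ne y$. Hence $\|T\omega_2\|^2\le|S|^2\|T\|_2^2/N(N-1)$, and $|S|/N\le2(1-\lambda)$.
\end{proof}

\subsection{The structure of $V_4$}

\begin{prop}\label{P.V4}
We have $w=1$. Writing $U=U_-$, the following hold.
\begin{enumerate}
\item $d(U)=(1+o(1))\delta^2$, and both summands of $V_4^+$ have dimension of order $\delta^4$.
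\item $C(U)=2+o(1)$, and $C=4+o(1)$ on the other three summands of $V_4^\pm$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $Y\subset V_4^+$ be irreducible. The element $y=1_Y/d(Y)-f_4/d_4$ is uncappable, and $\|y\|_2^2\le1/d(Y)\le\delta/d_3$. By \eqref{eq.spread} and Lemma~\ref{L.trace}(1),
\[
\lambda(Y)-\lambda_4=\langle\hat y\omega_2,\omega_2\rangle=o(1-\lambda).
\]
So $C=4+o(1)$ uniformly on $V_4^+$.

Now take $z\in\End(V_5^+)$ from \eqref{eq.z} and use Lemma~\ref{L.trace}(3) with $a=2$, $b=3$. By \eqref{eq.znorm} and \eqref{eq.Cn}, $\phi(z)=(2+o(1))(1-\lambda)$. By \eqref{eq.spread} and $\|z\|_2^2\le1/d_3$, the term $\langle\hat z\omega_2,\omega_3\rangle$ is $o(1-\lambda)$. The element $z_R$ is the difference of two positive elements of trace one in $\End(V_4^+)$, so $\phi(z_R)=o(1-\lambda)$ by the first paragraph. Thus
\begin{equation}\label{eq.zL}
\phi(z_L)=(2+o(1))(1-\lambda).
\end{equation}
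Lemma~\ref{L.trace}(2) with the splitting $(1,3)$ gives $|\phi(z_L)|\le(2+o(1))(1-\lambda)\delta\|z_L\|_2$. With \eqref{eq.znorm} we obtain
\[
1-o(1)\le\delta^2\|z_L\|_2^2\le(1+o(1))/w .
\]
Hence $w=1$. Then $z_L+f_4/d_4$ is the marginal of $\xi$ on a window of colour $-$, so $\|z_L\|_2^2\le1/d(U)$. This gives $d(U)\le(1+o(1))\delta^2$, while $d(U)\ge d_3/\delta=\delta^2-2$.

This marginal lies in $U$ with probability $1-o(1)$, and $C$ is bounded. So \eqref{eq.zL} says that $C(U)=2+o(1)$. The complement of $U$ fills almost all of $V_4^-$, so there $C=4+o(1)$. Finally, by Lemma~\ref{L.both}, $d(U_+)$ is not $o(\delta^4)$ along any subsequence.
\end{proof}

Combining this with Lemma~\ref{L.short}(3), for a unit vector $\zeta$ whose window $[i,i+3]$ lies in $V_4$ we get
\begin{equation}\label{eq.three}
(i,i+3)_\zeta=\begin{cases}o(1)&\text{for colour }+,\\ -\|p_-\zeta\|^2+o(1)&\text{for colour }-.\end{cases}
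\end{equation}
In particular, $D_i\zeta+D_{i+3}\zeta=o(1)$ if this window lies in $U$ with probability $1-o(1)$.

Let $s\in\End(V_4^+)$ be a self-adjoint element of $W$ with $\Tr s^2=d_4$. By Proposition~\ref{P.V4}(1), $s$ and $s^{-1}$ are bounded. The next lemma says that $s$ exchanges the two halves of its window, as a crossing would.

\begin{lem}\label{L.transport}
Suppose that the window $[1,4]$ of $\psi$ has colour $+$ and lies in $V_4$. If $j,j'\in[1,4]$ and $|j-j'|=2$, then $D_j(s\psi)=sD_{j'}\psi+o(\|\psi\|)$. Consequently, for any $\eta$ and any strand $l\notin[1,4]$,
\[
\langle D_j(s\psi),D_l\eta\rangle=\langle D_{j'}\psi,D_l(s\eta)\rangle+o(\|\psi\|\,\|\eta\|).
\]
\end{lem}
\begin{proof}
By (M3), $\|D_j(s\psi)-sD_{j'}\psi\|^2=\langle t\psi,\psi\rangle$ for a positive $t\in\End(V_4^+)$. Take first $\psi=f_4$, bent into a vector with eight strands. Then $\xi=s\psi$ lies in $W$ and has norm $d_4^{1/2}$. Let $f'$ be $f_4$ acting on the strands $[5,8]$. We have $s\psi^i=f'\xi^{8-i}$ for $0\le i\le4$, so
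\[
D_j(s\psi)-sD_{j'}\psi=f'(D_j\xi+D_{9-j'}\xi).
\]
The pairs $\{j,9-j'\}$ are $\{6,1\}$, $\{2,5\}$, $\{8,3\}$ and $\{4,7\}$. These are the ends of the four windows of length four and colour $-$. By \eqref{eq.three}, the right-hand side is $o(d_4^{1/2})$. Thus $\Tr t=o(d_4)$. Both summands of $V_4^+$ have dimension of order $d_4$, so $\|t\|=o(1)$. The last assertion follows from (M1).
\end{proof}

\section{An exact crossing}\label{sec.exact}

The relations found so far hold up to $o(1)$. To make a relation exact, we normalize its defect, which is again an intertwiner, and show that the increments of the defect cannot sum to zero.

\subsection{A univalent vertex}

\begin{prop}\label{P.uni}
We have $U\otimes X\cong V_3$. In particular, $d(U)=N-2$.
\end{prop}
\begin{proof}
By Frobenius reciprocity, $U\otimes X=V_3\oplus R$, where $R$ does not contain $V_3$. As $V_4\otimes X=V_3\oplus V_5$, we have $R\subset V_5$. Also $d(R)=\delta d(U)-d_3=o(\delta^3)$.

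Suppose $R\ne0$. Let $\zeta\in P_5$ be the projection $1_R$, bent into a vector and normalized. Its windows $[1,5]$ and $[6,10]$ lie in $V_5$, and its windows $[1,4]$ and $[7,10]$ lie in $U$. The partial trace of $1_R$ over the last strand is $(d(R)/d(U))1_U$, so
\[
\|e_5\zeta\|^2=\frac{d(R)}{\delta\,d(U)}=o(1).
\]
We evaluate the terms of $\sum_j(6,j)_\zeta=0$.
\begin{itemize}
\item The term $j=6$ equals one.
\item The terms $j=5,7$ and $j=4,8$ are $o(1)$ by Lemma~\ref{L.short}.
\item The term $j=9$ is $o(1)$ by \eqref{eq.three}, because $[6,9]$ has colour $+$.
\item By \eqref{eq.three}, $D_{10}\zeta=-D_7\zeta+o(1)$ and $D_1\zeta=-D_4\zeta+o(1)$. So the terms $j=10,1$ are $o(1)$.
\item The window $[2,5]$ has colour $+$ and lies in $V_4$. Letting $s$ act there, Lemma~\ref{L.transport} gives $\langle D_2\zeta,D_6\zeta\rangle=\langle D_4(s^{-1}\zeta),D_6(s\zeta)\rangle+o(1)$. This is $o(1)$ by Lemma~\ref{L.short}(2).
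\end{itemize}
Therefore $(3,6)_\zeta=-1+o(1)$. The window $[3,6]$ lies in $V_4$ with probability $1-o(1)$, so by \eqref{eq.three} it lies in $U$ with probability $1-o(1)$.

Let $p,p'\in\End(X^6)$ be the projections onto $U$ on the windows $[1,4]$ and $[3,6]$. Taking partial traces onto the two middle strands gives
\[
\Tr(pp')=d(U)^2/d_2=(1+o(1))\delta^2 .
\]
Up to sc[a]lars, $\zeta$ is an isometry $\bar U\to X^6$, and a non-zero vector of $W$ is an isometry $V_2\to X^6$. Both are fixed by $p$ and $p'$ up to $o(1)$. Since $\bar U\not\cong V_2$, inequality \eqref{eq.count} gives $\Tr(pp')\ge(2-o(1))\delta^2$. This is a contradiction.
\end{proof}

\subsection{Relations with two crossings}
Let $u_+\in\Cat_+$ be the object $X^2$ starting with colour $+$. From now on a \emph{leg} is a tensor factor $u_+$. The object $u_+$ is a special Frobenius algebra of dimension $N$, whose multiplication $m$ and unit $\iota$ are Temperley--Lieb diagrams. A subscript $i$ means that a morphism acts starting at the $i$-th leg.

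\begin{prop}\label{P.flat}
There is a self-adjoint $\sigma\in\End(u_+\otimes u_+)$, invariant under rotation by one leg, such that
\begin{gather*}
\sigma^2=1,\qquad m\sigma=m,\qquad\sigma(\iota\otimes1)=1\otimes\iota,\\
m_2\sigma_1\sigma_2=\sigma m_1,\qquad m_1\sigma_2\sigma_1=\sigma m_2 .
\end{gather*}
On $V_4^+$ we have $\sigma=\pm s+o(1)$.
\end{prop}
\begin{proof}
Put $\xi=p_--\frac{N-2}{d_4}f_4$, and let $\epsilon$ be its eigenvalue under rotation by two strands. For dimension reasons $U$ is self-dual, so $\epsilon^2=1$. We use the triple point formula of Jones \cite{Jon12}, in the form proved by Snyder \cite{Sny13}. It states that if $\delta>2$, $w=1$ and a summand of $V_k^-$ is a univalent vertex of its principal graph, then the ratio $r$ of the dimensions of the two summands of $V_k^+$ satisfies
\[
r+\frac1r=2+\frac{2+\epsilon+\epsilon^{-1}}{[k][k+2]} .
\]
If $\epsilon=-1$, then $r=1$. This is impossible, since dimensions are integers and $d_4=N^2-3N+1$ is odd. So $\epsilon=1$.

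Let $e$ be the unnormalized cup--cap diagram on the strands $4,5$. By Proposition~\ref{P.uni},
\[
p_-\otimes1=\delta\,(p_-\otimes1)\,e\,(p_-\otimes1).
\]
Substituting $p_-=\xi+\frac{N-2}{d_4}f_4$, we get a rule for two copies of $\xi$ joined by three consecutive strands. It rewrites them as a combination of diagrams with at most one $\xi$, and its coefficients depend only on $N$. Up to rotation, there is only one way to join two copies of $\xi$ in this manner.

The planar algebra $Q$ of the group $S_N$, with $\Cat_+=\Rep S_N$, also has $k=4$, $w=1$, $\epsilon=1$ and a summand of dimension $N-2$ in $V_4^-$. So its generator $\xi$ obeys the same rule. In $Q$, the Temperley--Lieb diagrams and the distinct diagrams with one uncapped $\xi$ are linearly independent, because $\delta>2$ \cite{Jon01}. Consider a linear relation of $Q$ in which each diagram contains at most one $\xi$, or two copies sharing at least three consecutive strands. The rule reduces such a relation to the trivial one, so it holds in $P$ as well.

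In $Q$, the flip of $\C^N\otimes\C^N$ is a combination of $\xi$ and Temperley--Lieb diagrams. Define $\sigma$ in $P$ by the same combination. All the asserted relations hold for the flip, and they have the form just described. In the last two, the two crossings share one leg, and $m$ joins them by a third strand. Finally, on $V_4^+$ the element $\sigma$ has square $f_4$ and, like the flip, trace $-1$. So it differs from $\pm s$ by $o(1)$.
\end{proof}

Thus a leg can be pulled across any non-crossing partition. It remains to pull it across $\sigma$.

\subsection{The braid relation}

\begin{prop}\label{P.braid}
We have $\sigma_1\sigma_2\sigma_1=\sigma_2\sigma_1\sigma_2$.
\end{prop}
\begin{proof}
Suppose that $\zeta=\sigma_1\sigma_2\sigma_1-\sigma_2\sigma_1\sigma_2$ is non-zero. We view it as a vector with output legs $1,2,3$ and input legs $6,5,4$. Rotation by one leg maps $\zeta$ to $-\zeta$. Proposition~\ref{P.flat} gives
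\begin{equation}\label{eq.kill}
\iota_1^*\zeta=0,\qquad m_1\zeta=0,\qquad m_2\sigma_1\zeta=0,\qquad m_1\sigma_2\zeta=0 .
\end{equation}
Indeed, $\iota_1^*$ maps both terms of $\zeta$ to $\sigma\iota_3^*$, and $m_1$ maps both to $\sigma m_2$. For the third equation, use $m_2\sigma_1=\sigma m_1\sigma_2$ to compute
\[
m_2\sigma_1\sigma_2\sigma_1\sigma_2=\sigma m_1\sigma_1\sigma_2=\sigma m_1\sigma_2=m_2\sigma_1=m_2\sigma_2\sigma_1 .
\]
The fourth equation follows from the third. By rotation, \eqref{eq.kill} holds in all positions. So every leg of $\zeta$ lies in $V_2$, and this remains true after applying crossings. Two neighbouring legs of such a vector lie in $V_4$ as soon as $m$ kills them.

Put $E_i=D_{2i-1}+D_{2i}$, and write $\{i,j\}_\psi=\Re\langle E_i\psi,E_j\psi\rangle/\|\psi\|^2$. If the legs $i,i+1$ of $\psi$ lie in $V_4$, then Proposition~\ref{P.V4}(2) and Lemma~\ref{L.transport} give
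\[
\{i,i+1\}_\psi=o(1),\qquad\{i,j\}_\psi=\{i+1,j\}_{\sigma_i\psi}+o(1)\quad(j\ne i,i+1),
\]
and the second formula also holds with $i$ and $i+1$ exchanged. By \eqref{eq.kill}, the numbers $\{1,j\}_\zeta$ with $j=2,3,5,6$ are therefore $o(1)$. Moreover $\{1,4\}_\zeta=\{3,4\}_\eta+o(1)$, where $\eta=\sigma_2\sigma_1\zeta$. As $\{1,1\}_\zeta=2+o(1)$ and $\sum_jE_j\zeta=0$, we get $\{3,4\}_\eta=-2+o(1)$. By \eqref{eq.sum}, the mean of $C$ on the legs $3,4$ of $\eta$ is then $o(1)$. These legs lie in $V_2\otimes V_2=V_0\oplus V_2\oplus V_4$, where $C$ is close to $0$, $2$ and $4$. Hence they lie in $V_0$ with probability $1-o(1)$.

We now compute this probability exactly. For $y\in\End(u_+^{\otimes n})$ define
\[
\Lambda(y)=\frac1N\ptr_{n+1}\bigl(\Sigma(1\otimes y)\Sigma^*\bigr),\qquad\Sigma=\sigma_n\cdots\sigma_1 ,
\]
where the partial trace is over the last leg. This map is positive. In pictures, it surrounds $y$ by a closed leg and divides by $N$. By Proposition~\ref{P.flat}, it fixes non-crossing partitions and commutes with attaching them to the legs of $y$. So for $n=2$ it acts on the line $W$ by a scalar $\theta$. Let $\xi_0\neq0$ be the component of $\sigma$ in $W$. Since $\eta=\sigma_1-\Sigma(1\otimes\sigma)\Sigma^*$, we find
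\begin{align*}
\ptr_3\eta&=N(\sigma-\Lambda(\sigma))=N(1-\theta)\xi_0,\\
\|\eta\|^2&=2N\langle\sigma-\Lambda(\sigma),\sigma\rangle=2N(1-\theta)\|\xi_0\|^2 .
\end{align*}
The probability in question is
\[
\frac{\|\ptr_3\eta\|^2}{(N-1)\|\eta\|^2}=\frac N{N-1}\cdot\frac{1-\theta}2 ,
\]
and so $\theta=-1+o(1)$.

Finally, consider the projection $1\otimes p_-\otimes1\in\End(u_+^{\otimes3})$, with one extra strand on each side. Write $p_-=\xi+\tau f_4$ with $\tau=(N-2)/d_4=o(1)$. The element $1\otimes\xi\otimes1$ arises from a vector of $W$ by doubling two opposite legs with $m^*$. Hence
\[
\Lambda(1\otimes p_-\otimes1)=1\otimes(\theta\xi+\tau f_4)\otimes1 .
\]
This element is positive. Restricting to $U$ gives $\theta(1-\tau)+\tau\ge0$, which contradicts $\theta=-1+o(1)$.
\end{proof}

\section{The classification}\label{sec.main}

\subsection{Identifying the category}

\begin{thm}\label{T.cat}
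In the setting of Section~\ref{secc.setting}, for all sufficiently late terms, $\Cat_+$ is equivalent to $\Rep K$ with $K=A_N$ or $K=S_N$. The equivalence maps $u_+$ to the algebra $\C^N$.
\end{thm}
\begin{proof}
The relations of a special Frobenius algebra of dimension $N$, together with those of Propositions \ref{P.flat} and \ref{P.braid} and their adjoints, present the linear category of all partitions \cite{Com20}. We obtain a monoidal $*$-functor from this category to $\Cat_+$. By positivity it kills negligible morphisms, so it induces a unitary tensor functor $\Phi\colon\Rep S_N\to\Cat_+$ with $\Phi(\C^N)=u_+$. As $u_+$ generates $\Cat_+$, the functor is dominant and $\Cat_+$ is a fusion category.

We use two known results. First, by \cite[Prop.~6.1]{BN11}, the right adjoint of $\Phi$ maps $1$ to a commutative algebra $\Alg$ in the Drinfeld centre of $\Rep S_N$. The category $\Cat_+$ is that of $\Alg$-modules in $\Rep S_N$, and $\Phi$ is the free module functor. In particular, $\Alg$ is separable and $\Alg^{S_N}=\C$. Second, by \cite[Thm.~3.5.1]{Dav10}, such an algebra is induced from a subgroup $K\subset S_N$ and a twisted group algebra $\Blg$ of a normal subgroup $L$ of $K$. Here $K$ acts on $\Blg$ by automorphisms, and $L$ acts by conjugation. Consequently $\Blg^K=\C$ and
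\begin{equation}\label{eq.moments}
\dim P_n=\dim\Mor_K\bigl((\C^N)^{\otimes n},\Blg\bigr)=\frac1{|K|}\sum_{h\in K}\Tr(h|\Blg)\fix(h)^n .
\end{equation}
Since $\dim P_2=2$ and $\Blg$ contains the trivial representation, $K$ is doubly transitive.

The trace $Y\mapsto\dim\Mor(1,Y)$ is faithful on the fusion algebra of $\Cat_+$. By \eqref{eq.moments}, the element $u_+$ of this algebra is annihilated by the polynomial $\prod_{h\in K}(x-\fix(h))$. The fusion algebra acts on diagrams with a hole of colour $+$ and no boundary points, and $u_+$ has the eigenvalue $\mu^2$ there. Hence $\mu^2=\fix(h)$ for some $h\in K$. This $h$ is non-trivial and moves $o(N)$ points. By Bochert's classical theorem, $K\supset A_N$.

So either $L=1$ or $L\supset A_N$. Assume the latter. Since $\Blg^K=\C$, the group $K$ permutes the simple summands of $\Blg$ transitively, while $L$ fixes each of them. There are thus at most two summands, of equal size, and $|L|=\dim\Blg$ is a square or twice a square. But an odd prime in $(N/2,N]$ divides $|L|$ exactly once. Therefore $L=1$. Then $\Alg$ is the algebra of functions on $S_N/K$ with trivial grading, and $\Cat_+$ is equivalent to $\Rep K$.
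\end{proof}

\begin{proof}[Proof of Theorem \ref{T.A}]
Suppose that no $c$ works in case (1). Then there is a sequence of counterexamples with $2\le|S|=o(N)$. This is case (A) of Section~\ref{secc.setting}. There $\Cat_+=\Rep G$, so Theorem~\ref{T.cat} gives a contradiction.

For case (2) we use Babai's theorem \cite{Bab81}. It states that in a primitive coherent configuration of rank at least three on $N$ points, any two points $x\ne y$ are distinguished by at least $(\sqrt N-1)/2$ points $y'$. Here distinguished means that $(y',x)$ and $(y',y)$ lie in different relations. The permutation $g$ preserves the orbitals of $G$, so a point fixed by $g$ does not distinguish $x$ from $gx$. If $c\le1/4$, then $2\le|S|\le c\sqrt N<(\sqrt N-1)/2$. So $G$ has only two orbitals, and case (1) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T.B}]
If no $c$ works, the counterexamples form a sequence as in case (B) of Section~\ref{secc.setting}. Theorem~\ref{T.cat} gives alternative (1) if $\Cat_+=\Rep G$, and alternative (2) otherwise. The categories $\Cat_+$ and $\Cat_-$ are Morita equivalent, so they have the same global dimension $|K|$.
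\end{proof}

\subsection{Consequences}

\begin{cor}\label{C.alt}
For all sufficiently large $N$, the following hold.
\begin{enumerate}
\item An infinite primitive quantum group $G\subset S_N^+$ generates $S_N^+$ together with any one transposition or 3-cycle.
\item If $G\subsetneq S_N^+$ is infinite and 4-transitive, then the spectrum of $\chi$ in $C^{\rm u}(G)$ lies in $[0,(1-c)N]\cup\{N\}$.
\item If $A_N\subset G\subset S_N^+$, then $G$ is $A_N$, $S_N$ or $S_N^+$.
\end{enumerate}
\end{cor}
\begin{proof}
The quantum group generated in (1) is infinite. It is primitive, since its orbitals are unions of orbitals of $G$. So Theorem~\ref{T.A} applies. Part (2) is contained in Theorem~\ref{T.B}. In (3), suppose $G\ne S_N^+$. By Theorem~\ref{T.A}, $\Mor(u^{\otimes2},u^{\otimes2})$ has dimension $15$, since the equivalence of Theorem~\ref{T.cat} maps $u$ to $\C^N$. So it coincides with the corresponding space for $A_N$ and contains the flip. Hence $G$ is classical.
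\end{proof}

\subsection{The exceptional families}

\begin{ex}\label{E.twist}
Let $N\ge11$ and $K\in\{A_N,S_N\}$. Twist $K$ by the non-trivial 2-cocycle on the dual of $L=\langle(12)(34),(56)(78)\rangle$. The algebra $\C^N$ is a direct sum over the orbits of $L$, and each summand is graded by a group of order at most two. So the twisted algebra is still commutative, and the twist $G$ of $K$ is a quantum subgroup of $S_N^+$. It has the same moments as $K$, so it is 4-transitive. It contains all 3-cycles on $\{9,\dots,N\}$, as these centralize $L$. It is not classical, because $L$ is not normal in $K$. For twists of this kind see \cite{Bic00,MRV19}.
\end{ex}

\begin{ex}\label{E.dual}
Let $\Z_N\subset S_N$ be generated by an $N$-cycle. Restriction to $\Z_N$ turns an $S_N$-equivariant $\C^N$-bimodule into a $\Z_N$-graded vector space. This is a fibre functor on the category of such bimodules. It maps the algebra $\bar X\otimes X$ to the group algebra $\C\Z_N\cong\C^N$. We obtain a quantum group $G\subset S_N^+$ whose planar algebra is that of $S_N$ with the colours exchanged. It has the same moments as $S_N$, so it is 4-transitive and $N-2$ lies in the spectrum of $\chi$. It satisfies alternative (2) of Theorem~\ref{T.B}.
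\end{ex}

\section{Concluding remarks and open problems}

A transvection in the 3-transitive group $AGL(d,2)$ moves half of the points, so $c<1/2$ in Theorem~\ref{T.A}(1).

\begin{quest}
Does Theorem~\ref{T.A}(1) hold for every $c<1/2$ once $N$ is large? Does its conclusion hold for all $N$ when $G$ is primitive and contains a 3-cycle?
\end{quest}

Theorem~\ref{T.B} fails for doubly transitive quantum groups. The group $PU_n$ has a twist acting on $n^2$ points (compare \cite{BBC11}), and for it the spectrum of $\chi$ accumulates at $n^2$. Beyond 3-transitivity, we used the hypothesis of Theorem~\ref{T.B} only in Lemma~\ref{L.spread}, to exclude small summands in both $V_4^+$ and $V_4^-$.

\begin{quest}
Does Theorem~\ref{T.B} hold for 3-transitive quantum groups?
\end{quest}

\begin{thebibliography}{McC26}
\bibitem[Bab81]{Bab81} L.~Babai, On the order of uniprimitive permutation groups, \emph{Ann. of Math.} 113 (1981), 553--568.
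\bibitem[Ban05]{Ban05} T.~Banica, Quantum automorphism groups of homogeneous graphs, \emph{J. Funct. Anal.} 224 (2005), 243--280.
\bibitem[Ban21]{Ban21} T.~Banica, Homogeneous quantum groups and their easiness level, \emph{Kyoto J. Math.} 61 (2021), arXiv:1806.06368.
\bibitem[BB09]{BB09} T.~Banica, J.~Bichon, Quantum groups acting on 4 points, \emph{J. Reine Angew. Math.} 626 (2009), 75--114.
\bibitem[BBC11]{BBC11} T.~Banica, J.~Bichon, S.~Curran, Quantum automorphisms of twisted group algebras and free hypergeometric laws, \emph{Proc. Amer. Math. Soc.} 139 (2011), 3961--3971.
\bibitem[Bic00]{Bic00} J.~Bichon, Quelques nouvelles d\'eformations du groupe sym\'etrique, \emph{C. R. Acad. Sci. Paris} 330 (2000), 761--764.
\bibitem[Boc92]{Boc92} A.~Bochert, Ueber die Classe der transitiven Substitutionengruppen, \emph{Math. Ann.} 40 (1892), 176--193.
\bibitem[BN11]{BN11} A.~Brugui\`eres, S.~Natale, Exact sequences of tensor categories, \emph{Int. Math. Res. Not.} (2011), 5644--5705.
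\bibitem[Com20]{Com20} J.~Comes, Jellyfish partition categories, \emph{Algebr. Represent. Theory} 23 (2020), 327--347.
\bibitem[Dav10]{Dav10} A.~Davydov, Modular invariants for group-theoretical modular data.~I, \emph{J. Algebra} 323 (2010), 1321--1348.
\bibitem[GJ16]{GJ16} S.~K.~Ghosh, C.~Jones, Annular representation theory for rigid C*-tensor categories, \emph{J. Funct. Anal.} 270 (2016), 1537--1584.
\bibitem[Gro20]{Gro20} D.~Gromada, Free quantum analogue of Coxeter group $D_4$, arXiv:2011.13242.
\bibitem[Gro22]{Gro22} D.~Gromada, Quantum symmetries of Hadamard matrices, arXiv:2210.02047.
\bibitem[Jon01]{Jon01} V.~F.~R.~Jones, The annular structure of subfactors, \emph{Monogr. Enseign. Math.} 38 (2001), 401--463.
\bibitem[Jon12]{Jon12} V.~F.~R.~Jones, Quadratic tangles in planar algebras, \emph{Duke Math. J.} 161 (2012), 2257--2295.
\bibitem[Jor70]{Jor70} C.~Jordan, \emph{Trait\'e des substitutions et des \'equations alg\'ebriques}, Gauthier-Villars, 1870.
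\bibitem[LMR20]{LMR20} M.~Lupini, L.~Man\v cinska, D.~E.~Roberson, Nonlocal games and quantum permutation groups, \emph{J. Funct. Anal.} 279 (2020), 108592.
\bibitem[McC26]{McC26} J.~P.~McCarthy, Maximality levels of the classical permutation group in the quantum permutation group, arXiv:2603.21759.
\bibitem[Mor17]{Mor17} S.~Morrison, A formula for the Jones--Wenzl projections, \emph{Proc. Centre Math. Appl. Austral. Nat. Univ.} 46 (2017), 367--378.
\bibitem[MRV19]{MRV19} B.~Musto, D.~Reutter, D.~Verdon, The Morita theory of quantum graph isomorphisms, \emph{Comm. Math. Phys.} 365 (2019), 797--845.
\bibitem[SX91]{SX91} P.~Sarnak, X.~Xue, Bounds for multiplicities of automorphic representations, \emph{Duke Math. J.} 64 (1991), 207--227.
\bibitem[Sny13]{Sny13} N.~Snyder, A rotational approach to triple point obstructions, \emph{Anal. PDE} 6 (2013), 1923--1928.
\bibitem[Wan98]{Wan98} S.~Wang, Quantum symmetry groups of finite spaces, \emph{Comm. Math. Phys.} 195 (1998), 195--211.
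\bibitem[\.Zuk03]{Zuk03} A.~\.Zuk, Property (T) and Kazhdan constants for discrete groups, \emph{Geom. Funct. Anal.} 13 (2003), 643--670.
\end{thebibliography}

\end{document}
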